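# Counting rescaling limits beyond the bicritical case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arfeux proved that a degenerating sequence of bicritical rational maps has at most two independent rescaling limits. We treat maps with any number of critical points. We prove that every holomorphic family has only finitely many non-monomial rescaling limits, settling the case of a question of Kiwi that Luo left open. The bound is linear in the order of the resultant, and it is optimal up to a logarithmic factor for every non-bicritical ramification type. For sequences, we prove the sharp bound $2d-2$ on the number of non-hyperbolic limits. We also extend Arfeux's classification to a class of sequences with arbitrary ramification.

## 1. Introduction

Let $(f_n)$ be a sequence of complex rational maps of degree $d\ge2$. A *rescaling* is a sequence of Möbius maps $(M_n)$ such that, for some $p\geq 1$, the maps $M_n^{-1}f_n^pM_n$ converge locally uniformly off a finite set to a rational map $g$ of degree at least $2$. The least such $p$ is the *period*, and $g$ is the *limit*. The limit is *monomial* if it is conjugate to some $z^{\pm D}$.

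Two rescalings $(M_n)$, $(L_n)$ are *dependent* if, along a subsequence, $L_n^{-1}f_n^lM_n$ and $M_n^{-1}f_n^{l'}L_n$ have nonconstant limits for some $l,l'\ge0$. "Independent" always means pairwise not dependent.

We assume that periods do not drop along subsequences. For finitely many rescalings this is arranged by extraction. Doing so replaces a limit by an iterative root, which does not affect being monomial, hyperbolic or postcritically finite (PCF).

A *holomorphic family* is $f_t=[P_t:Q_t]$, where $P_t,Q_t$ are forms of degree $d$, coprime for $t\ne0$, whose coefficients are holomorphic near $t=0$ and do not all vanish there. Its rescalings are defined in the same way, using holomorphic families $M_t$ of degree one and $t\to0$. Its *resultant order* is
$$R=\operatorname{ord}_{t=0}\operatorname{Res}(P_t,Q_t).$$

Critical values are counted without multiplicity. A map has between $2$ and $2d-2$ of them, and exactly $2$ if and only if it is bicritical.

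### Previous results

* Kiwi [K] proved that at most $2d-2$ independent rescalings have non-PCF limits, and classified the quadratic case. He asked whether the number of non-monomial limits is finite.
* Arfeux [A] extended the classification to bicritical maps. There are at most two independent rescalings of period at least $2$. The first has a parabolic limit of degree $d$. The second has larger period and a polynomial limit of degree $d$. See also [NP].
* Arfeux and Cui [AC] found, for each $d\ge3$, families with arbitrarily many non-monomial limits. Luo [L] found *sequences* with infinitely many, and stated that the question remains open for holomorphic families.
* Finiteness is known for families of Newton maps [N] and of polynomials. For polynomials, Hsia, Nie and Wu [HNW] determined the possible periods and degrees.
* Favre and Gong [FG] extended Kiwi's non-PCF finiteness theorem to generalized rescalings. They note that for holomorphic families their results add nothing to [K].

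### New results

**Theorem 1.** *A holomorphic family with at most $m$ critical values and resultant order $R$ has at most*
$$m(R+1)+1$$
*independent rescalings with non-monomial limit. The same bound, with the same $R$, holds for every base change $f_{t^k}$.*

The next theorem shows that the dependence on $R$ is nearly optimal. It also shows that a uniform bound such as Arfeux's characterizes bicritical maps.

**Theorem 2.** *Let $h$ be any rational map of degree $d\geq 3$ that is not bicritical.*

*(a) For arbitrarily large $R$, there is a holomorphic family $M_t\circ h$, with $M_t$ Möbius, that has resultant order $R$ and at least $R/(3d\log_2R)$ independent rescalings with non-monomial limit.*

*(b) Some sequence $M_n\circ h$ has infinitely many independent rescalings with non-monomial limit.*

For sequences there is still a uniform bound, which also covers PCF limits such as Chebyshev, Misiurewicz and Lattès maps.

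**Theorem 3.** *A sequence of degree $d$ maps with at most $m$ critical values has at most $m$ independent rescalings with non-hyperbolic limit. In any set of independent rescalings, all but at most $2m$ have limits that are both hyperbolic and PCF. For every $d\geq2$, the first bound is attained with $m=2d-2$.*

Finally, call $(f_n)$ *transverse* if there are Möbius maps $A_n,B_n$ such that

* $B_n^{-1}f_nA_n$ converges to a map $h$ of degree $d$, and
* $B_n^{-1}A_n$ converges, off one point, to a constant that is not a critical value of $h$.

**Theorem 4.** *A transverse sequence with at most $m$ critical values has at most $m$ independent rescalings. Given a nonempty set of independent rescalings, the following hold along a subsequence.*

*(a) $(A_n)$ is a rescaling of some period $q\ge2$. Its limit $g$ has degree $d$ and a fixed point $\alpha$ of multiplier $1$.*

*(b) Each given rescaling independent of $(A_n)$ has period greater than $q$. Its limit is conjugate to a polynomial, of degree $d$ if $m=2$. If there is such a rescaling, a critical point of $g$ eventually maps to $\alpha$.*

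*Every bicritical sequence diverging in moduli space has a transverse subsequence.*

Thus the case $m=2$ recovers Arfeux's classification of rescaling limits [A, Theorem 2]. We do not determine whether the logarithmic gap between Theorems 1 and 2 can be closed.

## 2. Preliminaries

### The Berkovich line

Let $\mathbb L$ be the completed field of Puiseux series over $\mathbb C$, with $|t|=e^{-1}$. Let $\mathbf P$ be its Berkovich projective line, $\zeta$ the Gauss point, and $\rho$ the hyperbolic metric. Write $\zeta(a,r)$ for the point given by the disc $|z-a|\le r$. A *direction* at $x$ is a component of $\mathbf P\setminus\{x\}$. The directions at a type II point form a copy of $\mathbb P^1(\mathbb C)$.

We use the following standard facts; see [BR, Chapter 9], [Fa, §3] and [K, §3]. A map $f\in\mathbb L(z)$ of degree $d\geq1$ acts continuously on $\mathbf P$ and preserves types. Every point has $d$ preimages, counted with local degree.

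Let $x$ be of type II, and choose coordinates in which $x$ and $f(x)$ are both the Gauss point. Then $f$ reduces to $[HP_0:HQ_0]$ with $P_0,Q_0$ coprime. The *tangent map* $T_xf=[P_0:Q_0]$ has degree $\deg_xf\geq1$ and sends directions at $x$ to directions at $f(x)$. We write it as $U\mapsto f_*U$. Let $\mu(U)$ be its local degree at $U$, and let $s(U)$ be the order of $H$ at $U$.

**(B1)** Each point of $f_*U$ has $s(U)+\mu(U)$ preimages in $U$, and every other point has $s(U)$. Hence $f(U)=f_*U$ if $s(U)=0$, and $f(U)=\mathbf P$ otherwise.

**(B2)** The map $f$ sends a short initial segment of $U$ onto an initial segment of $f_*U$, multiplying lengths by $\mu(U)$. At a type III point the two directions have distinct images, and the same holds for both with factor $\deg_xf$.

**(B3)** $U$ contains $2s(U)+\mu(U)-1$ critical points, counted with multiplicity. Indeed, the Jacobian of $f$ reduces to a nonzero multiple of $H^2\operatorname{Jac}(P_0,Q_0)$.

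In particular, a direction without critical points is mapped bijectively and isometrically onto a direction.

A type II point $x$ of period $p$ is *repelling* if $\deg T_xf^p\ge2$. A holomorphic family defines a map $f$ over $\mathbb C((t))\subset\mathbb L$. By [K, §3], $M_t$ is a rescaling of period $p$ exactly when $x=M(\zeta)$ is repelling of period $p$. Its limit is then $T_xf^p$. Two rescalings are dependent exactly when their points lie in the same cycle. Below, "repelling cycle" always means a cycle of type II points.

The following is a variant of [K, Proposition 6.1].

**Lemma 5 (from sequences to families).** *Suppose each $f_n$ has at most $m$ critical values. Fix finitely many Möbius sequences $(M_{i,n})$ and an integer $l_0$. There are a subsequence, a holomorphic family $f_t$ with at most $m$ critical values, and Möbius families $M_{i,t}$ such that $M_{j,n}^{-1}f_n^lM_{i,n}$ and $M_{j,t}^{-1}f_t^lM_{i,t}$ have the same limit for all $i,j$ and $0\le l\le l_0$.*

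*Proof.* Regard maps of degree $D$ as points of $\mathbb P^{2D+1}$. Consider all tuples
$$\big(f,\ (M_i)_i,\ (M_j^{-1}f^lM_i)_{i,j,l}\big)$$
in which $f$ has degree $d$ and at most $m$ critical values, and the $M_i$ are Möbius. They form a constructible subset $X$ of a product of projective spaces. A subsequence of the given tuples converges to a point of $\overline X$. By curve selection, there is a holomorphic arc that equals this point at $t=0$ and lies in $X$ for $t\ne0$. Convergence of coefficients implies convergence to the reduced map off a finite set. ∎

If $l_0$ is a common multiple of the periods, this construction preserves periods, limits and independence. It also preserves transversality when $A_n,B_n$ are included among the Möbius sequences.

### Capturing critical values

From now on $f\in\mathbb L(z)$ has degree $d\ge2$ and at most $m$ critical values. The idea of counting cycles by the critical orbits they trap is Kiwi's. Lemmas 7 and 10 are versions of Arfeux's branch lemma and non-critical annulus lemma.

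**Lemma 6.** *If a direction $U$ at a type II point $x$ contains a critical point, then $f_*U$ contains a critical value.*

*Proof.* Put $y=f(x)$. Let $\Omega$ be the component of $\mathbf P\setminus f^{-1}(y)$ containing an initial segment of $U$. By connectedness, $f(\Omega)\subset f_*U$.

Write $\Omega=U_1\cap\dots\cap U_r$, where $U_1=U$ and the $U_i$ are directions at the boundary points of $\Omega$. The complements of the $U_i$ are disjoint. Counting preimages of $y$ gives $\sum_i(d-s(U_i))=d$. By (B3), the number of critical points in $\Omega$ is
$$2d-2-\sum_i\big(2d-1-2s(U_i)-\mu(U_i)\big)=\sum_i(\mu(U_i)+1)-2.$$
By hypothesis, $\mu(U)\ge2$ or $s(U)\ge1$, and in the second case $r\ge2$. So this number is positive. ∎

Call a direction $U$ *stable* if $f^n(U)\ne\mathbf P$ for all $n$, that is, if $f^n(U)=f_*^nU$ for all $n$. Call a periodic type II point *special* if it is repelling, or if it has a non-stable direction with infinite $f_*$-orbit. Being special is a property of the cycle, and is unchanged when $f$ is replaced by an iterate.

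**Lemma 7.** *If a direction $U$ at a type II point $x$ is mapped into itself by an iterate of $f$, then $U$ contains no special point. Stable directions at distinct special points are disjoint.*

*Proof.* Let $x'\in U$ be periodic of type II. Take an iterate $\varphi$ with $\varphi(U)\subset U$ and $\varphi(x')=x'$. Normalize so that $U=\{|z|<1\}$ and $x'=\zeta(0,r)$ with $r<1$. On $U$ we have $\varphi=\sum a_nz^n$ with $|a_n|\le1$. The degree $D=\deg_{x'}\varphi$ satisfies $|a_D|r^D=r$, so $D=1$. The directions at $x'$ not containing $x$ lie in $U$, so they are stable. The remaining direction is fixed. Thus $x'$ is not special.

Now suppose stable directions $U,U'$ at distinct special points $x,x'$ meet. Then $x'\in U$ or $x\in U'$, say the former. An iterate fixing $x$ and $x'$ maps $U$ onto a direction at $x$ containing $x'$, hence onto $U$. This contradicts the first part. ∎

A special cycle *captures* a critical value if that value lies in a stable direction at a point of the cycle. By Lemma 7, **each critical value is captured by at most one cycle, at a unique point and in a unique direction.**

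**Lemma 8.** *Let $U$ be a direction at a special point, containing a critical point of some iterate of $f$. Suppose the $f_*$-orbit of $U$ is infinite, or lands on a cycle of stable directions with nonzero multiplier. Then some $f_*^nU$ is stable and contains a critical value.*

*Proof.* Some $f_*^nU$ contains a critical point of $f$, since otherwise all iterates would be injective on $U$. Only finitely many $n$ have this property. In the first case this is because only finitely many directions along the cycle contain critical points. In the second case it follows from (B3). Take the last such $n$. Then $f_*^{n+1}U$ is stable by (B3), and contains a critical value by Lemma 6. ∎

For a type II point $o$, let $\Gamma_o$ be the convex hull of $\{o\}\cup f^{-1}(o)$.

**Lemma 9.** *If a repelling cycle avoids $\Gamma_o$, its limits are conjugate to polynomials. At each point $x$ of the cycle with $\deg_xf\ge2$, some stable direction contains a critical point. In particular, the cycle captures a critical value at $f(x)$.*

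*Proof.* At each point of the cycle, one direction contains $\Gamma_o$. Label it $\infty$ and call the other directions finite. A finite direction contains no preimage of $o$. By (B1), its image is a direction not containing $o$, hence a finite direction. So finite directions are stable, and the tangent maps along the cycle are polynomials. A polynomial of degree at least $2$ has a finite critical point, and (B3) applies to that direction. ∎

**Lemma 10.** *Let $x\ne x'$ be type II points. Suppose a rational map $\varphi$ fixes $[x,x']$ pointwise and has degree one at its interior type II points. Then the multipliers of $T_x\varphi$ and $T_{x'}\varphi$, at the two directions pointing into the segment, have product $1$.*

*Proof.* Normalize so that $x=\zeta(0,1)$ and $x'=\zeta(0,r)$ with $r<1$. Put $\psi(z)=\varphi(z)/z$. At an interior type II point, the tangent map of $\varphi$ is a Möbius map fixing $0$ and $\infty$. So $\psi$ has constant reduction in $\mathbb C^*$ there.

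Hence the connected set $\psi((x,x'))$ avoids $\zeta$ and lies in a single direction $\lambda\in\mathbb C^*$ at $\zeta$. It follows that $T_x\varphi(z)/z$ equals $\lambda$ at $0$, and $T_{x'}\varphi(z)/z$ equals $\lambda$ at $\infty$. The multipliers are $\lambda$ and $1/\lambda$. ∎

## 3. Proof of Theorem 1

Let $f$ be defined over $K=\mathbb C((t))$, and put $\Gamma=\Gamma_\zeta$. We count all non-monomial repelling cycles in $\mathbf P$, which also accounts for base changes.

By Lemma 9, at most $m$ repelling cycles avoid $\Gamma$. We will show that the other non-monomial cycles meet $\Gamma$ in a finite set. As in Benedetto's work on wandering domains [B], the discreteness of the valuation on $K$ is essential.

Let $\|a,b\|\le1$ be the chordal distance on $\mathbb P^1(\mathbb L)$. If $a,b$ lie in distinct directions at a type II point $x$, and neither direction contains $\zeta$, then
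$$\rho(\zeta,x)=-\log\|a,b\|.\tag{1}$$

**Step 1: the size of $\Gamma$.** We claim that
$$\sum_{y\in f^{-1}(\zeta)}\rho(\zeta,y)\le R.\tag{2}$$

Only finitely many directions at points of $f^{-1}(\zeta)$ meet $\Gamma$. Choose $\alpha\ne\beta$ in $\mathbb C$ whose directions at $\zeta$ are not $f_*$-images of any of these. We have
$$\operatorname{Res}(P-\alpha Q,P-\beta Q)=\pm(\alpha-\beta)^d\operatorname{Res}(P,Q).$$
Both forms on the left have Gauss norm at most $1$. Factoring them into linear forms gives
$$R\ \ge\sum_{f(a)=\alpha,\ f(b)=\beta}-\log\|a,b\|,$$
and every term is nonnegative.

For each $y\in f^{-1}(\zeta)$, choose two directions at $y$ mapped by $f_*$ to the directions of $\alpha$ and $\beta$. By (B1), they contain points $a_y,b_y$ with $f(a_y)=\alpha$ and $f(b_y)=\beta$. These directions avoid $\Gamma$, so $a_y$ retracts to $y$ on $\Gamma$. The pairs $(a_y,b_y)$ are therefore distinct, and (1) gives (2).

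**Step 2: non-monomial cycles separate postcritical points.** A complex map of degree at least $2$ is monomial if and only if it has a finite totally invariant set with at least two points. If $E$ is such a set for $A\circ B$, then $A^{-1}(E)$ is one for $B\circ A$. So being monomial does not depend on the point chosen in a cycle.

Let $x$ be any point of a non-monomial repelling cycle of period $p$, and let $g=T_xf^p$. The postcritical set $E$ of $g$ has at least three points. Otherwise $|E|=2$, the Riemann–Hurwitz formula gives $|g^{-1}(E)|=2$, and $E\subset g^{-1}(E)$ is totally invariant.

Each point of $E$ is a critical value of some $g^n=T_xf^{pn}$. By (B3) and Lemma 6, applied to $f^{pn}$, that direction contains a critical value of $f^{pn}$. Thus at least three directions at $x$ contain points $f^i(v)$, with $v$ a critical value of $f$ and $i\ge0$.

**Step 3: discreteness.** The critical values of $f$ form Galois orbits over $K$, of sizes $e_1,\dots,e_r$ with $\sum e_j\le m$. By the Newton–Puiseux theorem, a critical value in the $j$-th orbit is defined over $\mathbb C((t^{1/e_j}))$. So is its entire forward orbit. Put
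$$S=\bigcup_j e_j^{-1}\mathbb Z.$$
Then $|S\cap(0,\ell]|\le m\ell$ for every $\ell\ge0$.

Let $x\ne\zeta$ be as in Step 2. There are postcritical points $a,b$ in distinct directions at $x$, neither containing $\zeta$. In one of the charts $z$ and $1/z$ we have $|a|,|b|\le1$. Then (1) reads $\rho(\zeta,x)=\operatorname{ord}_t(a-b)$. This exponent occurs in the series of $a$ or of $b$, so $\rho(\zeta,x)\in S$.

Consequently each segment $(\zeta,y]$, with $y\in f^{-1}(\zeta)$, contains at most $m\rho(\zeta,y)$ points of non-monomial repelling cycles. By (2), $\Gamma$ contains at most $mR+1$ such points. Adding the cycles that avoid $\Gamma$ gives the bound $m(R+1)+1$. ∎

## 4. Proof of Theorem 2

We start with monomial cycles governed by a tent map, as in McMullen's example discussed in [K, §2], and make them non-monomial one at a time. The idea is the self-grafting of Cui and Peng used in [AC]. Here it is carried out by the implicit function theorem, without changing the resultant.

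### Normalization

The fibres of $h$ over three critical values contain at least $3d-(2d-2)=d+2$ points in total. A fibre with no simple point and at most one double point has at most $(d+1)/3$ points. So some critical fibre contains a simple point or two double points.

Composing $h$ on either side with constant Möbius maps does not affect the theorem. We may therefore assume that $h(0)=h(\infty)=0$, with local degrees $j$ at $0$ and $k$ at $\infty$, where
$$j=1,\ k\ge2\qquad\text{or}\qquad j=k=2.$$

For an integer $a\ge1$, put
$$f_v(z)=v+t^{-a}h(z),\qquad F(\sigma)=\begin{cases}j\sigma-a,&\sigma>0,\\-k\sigma-a,&\sigma<0.\end{cases}$$
If $h=[P:Q]$ and $v=v(t)$ is holomorphic, then $f_v=[P+t^avQ:t^aQ]$ has resultant order $R=ad$.

In this section, $O(t)$ means $t$ times a function holomorphic in all variables near $t=0$. For an integer $\sigma\ne0$ and $X\in\mathbb C^*$,
$$f_v(t^\sigma X)=v+t^{F(\sigma)}\big(c_\sigma X^{F'(\sigma)}+O(t)\big),\qquad c_\sigma\ne0.\tag{3}$$

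**Proposition 11.** *Take $N$ cycles of $F$ in $\mathbb Z\setminus\{0\}$, with maxima $0<\sigma_1<\dots<\sigma_N$. Let $e_i$ be the product of the slopes along the $i$-th cycle. There is a holomorphic germ $v(t)$ such that the maps $X\mapsto t^{\sigma_i}X$ are independent rescalings of $f_v$, with limits conjugate to $1-z^{e_i}$.*

We have $|e_i|\ge2$, because the translation $\sigma\mapsto\sigma-a$ has no cycle. The map $1-z^{e_i}$ has postcritical set $\{0,1,\infty\}$, so it is not monomial.

*Proof.* Put $\sigma_0=0$. We construct holomorphic germs $v_i(t)$, integers $n_i\ge0$, and holomorphic germs $\Theta_i(W,Z,t)$ at the origin, such that $t^{\sigma_i}$ divides $v_i-v_{i-1}$ for $i\geq1$, and
$$f_v^{n_i}(v+t^{\sigma_i}Z)=t^{\sigma_i}\Theta_i(W,Z,t)\quad\text{when } v=v_i+t^{\sigma_i}W.$$
We also require
$$\Theta_i(0,0,t)\equiv0,\qquad\alpha_i:=\partial_W\Theta_i(0)\ne0,\qquad\beta_i:=\partial_Z\Theta_i(0)\ne0.$$
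Start with $v_0=0$, $n_0=0$ and $\Theta_0=W+Z$.

For integers $\tau\ge\sigma>\sigma_i$ and bounded $W,Z$, these conditions imply
$$f_v^{n_i}(v+t^\sigma Z)=t^\sigma\big(\alpha_it^{\tau-\sigma}W+\beta_iZ+O(t)\big)\quad\text{when }v=v_i+t^\tau W.\tag{4}$$

*The return map.* Suppose the data are constructed up to index $i<N$. Let $\tau=\sigma_{i+1}$, let $\tau=\tau_0,\tau_1,\dots,\tau_r=\tau$ be its $F$-cycle, and let $v=v_i+t^\tau W$. We follow the orbit of $t^\tau X$. Formula (3) takes a point $t^{\tau_{l-1}}X'$ to a point $v+t^{\tau_l}Z$. We then continue as follows.

* If $\tau_l<0$, this point already equals $t^{\tau_l}(Z+O(t))$.
* If $0<\tau_l<\tau$, then $\sigma_b<\tau_l<\sigma_{b+1}$ for some $b\le i$, since distinct cycles are disjoint. As $t^{\sigma_{b+1}}$ divides $v-v_b$, formula (4) shows that $f_v^{n_b}$ takes the point to $t^{\tau_l}(\beta_bZ+O(t))$.
* If $l=r$, formula (4) shows that $f_v^{n_i}$ takes it to $t^\tau(\alpha_iW+\beta_iZ+O(t))$.

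Write $e=e_{i+1}$. Composing these steps gives an integer $p_{i+1}\ge1$ and a constant $\gamma\ne0$ with
$$f_v^{p_{i+1}}(t^\tau X)=t^\tau\big(\alpha_iW+\gamma X^e+O(t)\big),\qquad X\in\mathbb C^*.\tag{5}$$

*The choice of parameter.* Put $n_{i+1}=n_i+p_{i+1}$. By (4) and (5), wherever $\alpha_iW+\beta_iZ\ne0$ we have $f_v^{n_{i+1}}(v+t^\tau Z)=t^\tau\Psi(W,Z,t)$, with $\Psi$ holomorphic and
$$\Psi(W,Z,0)=\alpha_iW+\gamma(\alpha_iW+\beta_iZ)^e.$$
Choose $W_0\neq0$ with $\gamma(\alpha_iW_0)^{e-1}=-1$. At $(W_0,0,0)$,
$$\Psi=0,\qquad\partial_W\Psi=(1-e)\alpha_i\ne0,\qquad\partial_Z\Psi=-e\beta_i\ne0.$$
The implicit function theorem gives a germ $w(t)$ with $w(0)=W_0$ and $\Psi(w(t),0,t)=0$. The induction is completed by setting
$$v_{i+1}=v_i+t^\tau w(t),\qquad\Theta_{i+1}(W,Z,t)=\Psi(w(t)+W,Z,t).$$

*The limits.* Take $v=v_N$. At the stage just described, $v=v_i+t^\tau(W_0+O(t))$. So (5) gives the limit $\alpha_iW_0+\gamma X^e$. The substitution $X=\alpha_iW_0z$ conjugates it to $1-z^e$.

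*Independence.* Follow the point $\zeta(0,|t|^\tau)$ through the $p_{i+1}$ steps above. The steps supplied by (4) have local degree one, because their compositions have degree one in $Z$. So each point of local degree at least $2$ in this orbit is one of the points $\zeta(0,|t|^{\tau_l})$, and occurs just once during these steps. At least one such point occurs, since $|e|\ge2$. Hence $p_{i+1}$ is the exact period, and disjoint $F$-cycles give distinct cycles of $f_v$. ∎

### Counting cycles

Take $a=k^n-1$ with $n$ even and large.

If $j=1$, the first return map of $F$ to the integers in $(-a,0)$ is multiplication by $-k$ modulo $a$. Its $n$-th iterate is the identity. So $F$ has at least $(a-1)/n$ cycles in $\mathbb Z\setminus\{0\}$.

If $j=k=2$, then $F(\sigma)=2|\sigma|-a$. The odd integers in $(0,a)$ represent the nonzero residues modulo $a$ up to sign. On them, $\sigma\mapsto|F(\sigma)|$ is multiplication by $2$, whose $n$-th iterate is the identity. So $F$ has at least $(a-1)/(2n)$ cycles of odd integers.

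In either case, at most one cycle has no positive element, namely the fixed point of the left branch. Since $R=ad$ and $n\le\log_2R$, Proposition 11 applies with
$$N\ge\frac{a-1}{2n}-1\ge\frac a{3n}\ge\frac R{3d\log_2R}.$$
This proves (a).

For (b) we use a diagonal argument, as in [L]. The cycles above lie below $(k-1)a$. One of them contains $(k-1)a-k$ if $j=1$, and $a-4$ if $j=2$. Dividing by $a$ and letting $n$ grow, we obtain infinitely many rational cycles of the map $F$ with parameter $a=1$, whose maxima are positive and strictly increasing.

For each $N$, clear denominators in the first $N$ of these cycles and apply Proposition 11. The integers $p_i,e_i$ do not depend on $N$. Normalize the rescalings $L_{i,t}$ so that their limits are exactly $1-z^{e_i}$. In the $N$-th family, choose $t=t_N$ so small that, for all $i,i',l\le N$:

* $L_i^{-1}f^{p_i}L_i$ is within $1/N$ of $1-z^{e_i}$ on $1/N\le|z|\le N$;
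* $L_{i'}^{-1}f^lL_i$ is within $1/N$ of its limit in $\mathbb P^{2d^l+1}$.

The points of $\mathbb P^{2d^l+1}$ with constant reduced map form a closed set. Hence the resulting sequence has independent rescalings of periods $p_i$ and limits $1-z^{e_i}$, for all $i$. ∎

## 5. Proof of Theorem 3

By Lemma 5, it suffices to count repelling cycles of $f\in\mathbb L(z)$. By Lemma 8, a cycle with non-PCF limit captures a critical value, so there are at most $m$ such cycles. This is Kiwi's argument. The bound $2m$ will thus follow from the first assertion.

A non-hyperbolic cycle need not capture a critical value. When it does not, we will assign to it a critical value captured by a neighbouring cycle.

### Links

Let $U,U'$ be directions at special points $x,x'$, with $x'\in U$ and $x\in U'$. Call them *linked* if an iterate of $f$ fixes $[x,x']$ pointwise and $(x,x')$ contains no special point. The map $f$ is injective on such a segment, so $f_*$ sends linked directions to linked directions.

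**Lemma 12.** *(a) An attracting periodic direction is linked to at most one direction.*

*(b) Let $U$ be a non-stable periodic direction at a repelling point $x$, with multiplier of modulus greater than $1$. Then $U$ is linked to an attracting periodic direction $U'$. Moreover, some critical value is captured in a direction whose orbit converges to the cycle of $U'$.*

*Proof.* (a) Suppose two distinct linking segments start in the given direction. Neither contains the other, so they branch at a common interior point. At that point, a suitable iterate has a degree one tangent map with three fixed directions. This tangent map is the identity. By Lemma 10, the given direction has multiplier $1$ under that iterate, a contradiction.

(b) Choose an iterate $\varphi$ with $\varphi(x)=x$, $\varphi_*U=U$ and $\varphi(U)=\mathbf P$. Let $\lambda$ be the multiplier of $U$ under $\varphi_*$, so that $|\lambda|>1$. By (B3), $U$ contains critical points of $\varphi$. Let $y$ be the point of their convex hull nearest to $x$.

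Let $[x,x']$ be the longest initial segment of $[x,y]$ fixed pointwise by $\varphi$. By (B2), $x'\ne x$ and $x'$ is not of type III. Nor is $x'$ a classical critical point, since $\varphi$ expands lengths near such a point. So $x'$ is of type II.

Consider a type II point of $(x,x')$. The two directions along the segment are fixed, with $\mu=1$. The other directions contain no critical point of $\varphi$. By (B3), the tangent map has degree one and the other directions are stable. So the point is not special. By Lemma 10, the direction $U'$ at $x'$ containing $x$ has multiplier $1/\lambda$.

We claim that some direction at $x'$ contains a critical point of $\varphi$ and has an infinite $\varphi_*$-orbit converging to $U'$.

If $\deg_{x'}\varphi\ge2$, this follows from (B3) and the classical fact that an attracting fixed point with nonzero multiplier attracts an infinite critical orbit [M, §8].

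If $\deg_{x'}\varphi=1$, there is exactly one fixed direction besides $U'$, and all other directions have infinite orbits converging to $U'$. If $x'\ne y$, take the direction containing $y$, which is not fixed by the maximality of $[x,x']$. If $x'=y$, at least two directions other than $U'$ contain critical points, and one of them is not fixed. This proves the claim. In this degree one case, the direction found is non-stable by (B3).

In both cases $x'$ is special, so $U$ and $U'$ are linked. Lemma 8 supplies the critical value. ∎

### The upper bound

Let $\mathcal O$ be a repelling cycle with a non-hyperbolic limit $g$. We assign to it a critical value $v$.

1. Suppose $g$ has an infinite critical orbit that does not converge to an attracting cycle. By Lemma 8, $\mathcal O$ captures a critical value $v$ along that orbit.

Otherwise every critical orbit of $g$ is finite or converges to an attracting cycle, so $g$ has no indifferent cycle [M, §14]. Since $g$ is not hyperbolic, some critical orbit lands on a repelling periodic point $U$ of $g$.

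2. If the direction $U$ is stable, Lemma 8 again gives a critical value $v$ captured along that orbit.
3. If $U$ is not stable, let $v$ be given by Lemma 12(b).

We check that $v$ determines $\mathcal O$. Consider the unique direction in which $v$ is captured. If its orbit does not converge to an attracting cycle, we are in case 1 or 2, and the direction is based on $\mathcal O$. If it does, we are in case 3. Then $\mathcal O$ carries the cycle of directions linked to that attracting cycle, which is unique by Lemma 12(a).

The assignment is injective, so there are at most $m$ non-hyperbolic cycles.

### Sharpness

The following family combines $d-1$ copies of the quadratic phenomenon in [K, §2]. For $k$ near $k^0=(1,\dots,d-1)$, put
$$f(z)=-(1+t)z-t^2\sum_{i=1}^{d-1}\frac{k_i^2}{z-i}.$$
For $u\ne0$, the function $G_i=(f^2(i+tu)-i)/t$ extends holomorphically to $t=0$, where it equals
$$u+2i+k_i^2/u.$$
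This gives $d-1$ rescalings of period $2$, whose limits are parabolic at $\infty$.

The function $G_i$ has a simple critical point $u_i(t,k)$ near $-i$. Its critical value is $2i-2k_i+tE_i(t,k)$, with $E_i$ holomorphic. Put
$$k=k^0+t\kappa,\qquad c_i=i+tu_i,\qquad Y_i=-2\kappa_i+E_i(t,k).$$
Taylor expansion gives
$$f^2(c_i+t^3\omega)=i+t^2\big(Y_i-t^3\omega^2/i+O(t^4)\big),\qquad f(i+t^2Y)=-i-i^2/Y+O(t),$$
with holomorphic error terms for $Y\ne0$.

Consider the $d-1$ equations $f^3(c_i)-c_i=-it^3/16$ in the unknown $\kappa$. At $t=0$ they say $Y_i=-i/2$. They have a solution there, and their Jacobian in $\kappa$ is diagonal and invertible. So they have a holomorphic solution $\kappa(t)$, for which
$$t^{-3}\big(f^3(c_i+t^3\omega)-c_i\big)\longrightarrow-\frac i{16}-\frac{4\omega^2}i.$$
(Throughout, $i$ is the integer index.) This limit is conjugate to $z^2+1/4$, and the period is $3$.

The cycles with index $i$ lie in the directions $\pm i$ at $\zeta$, so all $2d-2$ cycles are distinct. Every limit has a parabolic point, hence is non-hyperbolic. Restricting to a sequence $t_n\to0$ finishes the proof. ∎

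## 6. Proof of Theorem 4

Apply Lemma 5 to $A_n$, $B_n$ and any finite nonempty set of independent rescalings. We obtain a map $f\in\mathbb L(z)$ with a repelling cycle, and a type II point $\xi=A(\zeta)$ such that:

* $\deg_\xi f=d$ and $\eta:=f(\xi)\ne\xi$;
* the direction $V$ at $\eta$ containing $\xi$ is not a critical value of $T_\xi f$.

Since $f^{-1}(\eta)=\{\xi\}$, every direction at $\xi$ maps onto a direction. Let $C$ be the union of $\{\xi\}$ and the directions at $\xi$ that are critical for $T_\xi f$. Outside $C$ the local degree is one, so every repelling cycle meets $C$. Also $f(C)\subset\mathbf P\setminus V$. By Lemma 7:

$(*)$ *No direction at a type II point both contains $\mathbf P\setminus V$ and is mapped into itself by $f$.*

**The midpoint is fixed.** Let $U$ be the direction at $\xi$ containing $\eta$. It contains $\mathbf P\setminus V$, so $(*)$ forces $f(U)=V$. Hence $U$ is not critical, and $f:U\cup\{\xi\}\to V\cup\{\eta\}$ is a homeomorphism preserving $\rho$.

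Let $w$ be the midpoint of $[\xi,\eta]$, a type II point, and put $r=\rho(w,\xi)$. Suppose $f(w)\ne w$, and let $U'$ be the direction at $w$ containing $\eta$. Both $w$ and $f(w)$ are at distance $r$ from $\eta$. So $f(w)\in U'$, and $w$ and $\eta$ lie in the same direction at $f(w)$.

The set $f(U')$ is a direction at $f(w)$ not containing $\eta$, hence not containing $w$. Therefore $f(U')\subset U'$, contradicting $(*)$. So $f(w)=w$.

**The point $\xi$ is periodic.** The closed $\rho$-ball of radius $r$ about $w$ lies in $U\cup\{\xi\}$, so $f$ maps it isometrically into itself. All the points $\xi_i=f^i(\xi)$ are thus at distance $r$ from $w$. Put
$$D_i=\{x:\xi_i\in[w,x]\}.$$
These closed discs are disjoint for distinct points $\xi_i$. We have $C\subset D_0=\mathbf P\setminus U$ and $f(C)\subset D_1=\mathbf P\setminus V$. Also $f(D_i)\subset D_{i+1}$ whenever $\xi_i\ne\xi$.

Some orbit returns to $C$, so $\xi$ is periodic, of some period $q\ge2$. The other points of its cycle lie in $U$, so $g=T_\xi f^q$ has degree $d$.

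**The parabolic point.** The map $f^q$ fixes $[w,\xi]$ pointwise, with degree one except at $\xi$. The Möbius map $T_wf$ moves the direction containing $\xi$, while its $q$-th iterate fixes that direction. Hence $T_wf^q$ is the identity. By Lemma 10, $\alpha:=U$ is a fixed point of $g$ with multiplier $1$.

A parabolic basin contains an infinite critical orbit [M, §10]. By Lemma 8, the cycle of $\xi$ captures a critical value.

**The other cycles.** Let $\mathcal O$ be another repelling cycle. Orbits starting in $(\xi,\eta)$ stay in the open ball of radius $r$ about $w$, where $f$ has degree one. So $\mathcal O$ avoids $\Gamma_\eta=[\xi,\eta]$. By Lemma 9, its limits are polynomials and it captures a critical value. Hence there are at most $m$ repelling cycles in all.

If $m=2$, only one critical value is available to $\mathcal O$. By Lemma 9, exactly one point of $\mathcal O$ has local degree at least $2$. A stable direction there contains a critical point of multiplicity $d-1$, so that degree is $d$ by (B3).

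If a direction $W$ at $\xi$ satisfies $g(W)\ne\alpha$, then $f(W)\subset D_1$, and so $f^q(W)=g(W)$. Thus any direction whose $g$-orbit avoids $\alpha$ is stable.

The cycle $\mathcal O$ meets a critical direction $W$ at $\xi$. If $W$ were stable, an iterate fixing $\xi$ and the points of $\mathcal O$ would map $W$ into itself, contradicting Lemma 7. So $W$ is a critical point of $g$ that eventually maps to $\alpha$. In particular $g(W)\ne W$.

The sets $f^i(W)\subset D_i$ for $0<i<q$, and the set $f^q(W)=g(W)$, are all disjoint from $W$. So the period of $\mathcal O$ exceeds $q$.

Since $q$ is at most each of the given periods, Lemma 5 transfers these conclusions back to a subsequence of $(f_n)$.

**Bicritical sequences are transverse.** After conjugation, $f_n(z)=B_n(z^d)$ with $B_n$ Möbius. Write $B_n^{-1}(z)=(a_1z+a_0)/(b_1z+b_0)$. Conjugating $f_n$ by $z\mapsto\lambda z$ replaces this map by $\lambda^{-d}B_n^{-1}(\lambda z)$. Since $d\ge2$, the intermediate value theorem gives $\lambda>0$ with
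$$\max(\lambda|a_1|,|a_0|)=\lambda^d\max(\lambda|b_1|,|b_0|).$$
We may therefore assume that the numerator and denominator of $B_n^{-1}$ both have coefficient norm $1$.

Along a subsequence, $B_n^{-1}$ then converges to a Möbius map or to a constant in $\mathbb C^*$. Divergence in moduli space excludes the first case. In the second, the subsequence is transverse, with $A_n=\mathrm{id}$ and $h=z^d$. ∎

## References

[A] M. Arfeux, *Approximability of dynamical systems between trees of spheres*, arXiv:1408.2118.

[AC] M. Arfeux and G. Cui, *Arbitrary large number of non trivial rescaling limits*, arXiv:1606.09574.

[B] R. Benedetto, *Wandering domains and nontrivial reduction in non-archimedean dynamics*, Illinois J. Math. 49 (2005).

[BR] M. Baker and R. Rumely, *Potential Theory and Dynamics on the Berkovich Projective Line*, AMS, 2010.

[Fa] X. Faber, *Topology and geometry of the Berkovich ramification locus for rational functions I*, Manuscripta Math. 142 (2013), 439–474.

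[FG] C. Favre and C. Gong, *Generalized rescaling limits of a sequence of rational maps*, arXiv:2605.10131.

[HNW] L.-C. Hsia, H. Nie and C. Wu, *Type II cycles of non-archimedean polynomials: realization and applications*, arXiv:2612.14431.

[K] J. Kiwi, *Rescaling limits of complex rational maps*, Duke Math. J. 164 (2015), 1437–1470.

[L] Y. Luo, *On hyperbolic rational maps with finitely connected Fatou sets*, arXiv:2004.02797.

[M] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton, 2006.

[N] H. Nie, *Iteration at the boundary of Newton maps*, arXiv:1803.08032.

[NP] H. Nie and K. Pilgrim, *Bounded hyperbolic components of bicritical rational maps*, arXiv:1903.08873.
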